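\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\IM}{\mathrm{IM}}
\newcommand{\Nik}{\mathrm{Nikodym}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Large point-line matchings in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct induced point-line matchings in $\F_q^d$, $q=p^t$, with no restriction on the degree $t$. As $p\to\infty$ they have the optimal size $q^{d-2^{1-d}-o(1)}$, uniformly in $t$, and their complements are Nikodym sets. For fixed $p$ we obtain size $q^{d-(p/(p+1))^{d-1}-o(1)}$. Over all finite fields at once we obtain size $\gg_d q^{d-\varepsilon_d}$ with $\varepsilon_d\ll\exp(-cd/\log d)$. Hunter, Pohoata, Verstra\"ete and Zhang had $O(1/\log\log d)+2\log t/\log p$ in place of $\varepsilon_d$.
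\end{abstract}
\maketitle

\section{Introduction}

\subsection{Induced matchings and Nikodym sets}
Throughout, $d\ge2$ and $q=p^t$ with $p$ prime. An \emph{induced matching} in $\F_q^d$ is a family of points $w_i$ and lines $\ell_i$ such that $w_i\in\ell_j$ exactly when $i=j$. Write $\IM(d,q)$ for the largest size of such a family. A \emph{Nikodym set} contains, for each $w\in\F_q^d$, all points other than $w$ of some line through $w$. Write $\Nik(d,q)$ for the smallest size of one. By \cite[Proposition 1.5]{HPVZ},
\begin{equation}\label{eq:dict}
 q\,\IM(d-1,q)\le q^d-\Nik(d,q)\le\IM(d,q).
\end{equation}

In the plane $\IM(2,q)\le q^{3/2}+q$ \cite{Vinh}, and the Hermitian unital attains this exponent when $q$ is a square. For prime $q$, Hunter, Pohoata, Verstra\"ete and Zhang \cite{HPVZ} proved $\IM(2,q)\gg q^{1.2334}$ and $\IM(d,q)\gg_d q^{d-O(1/\log d)}$. Krachun's square-difference-free sets \cite{Kr} raise the first exponent to $1.2527$, and Pohoata \cite{Po} reached $3/2-\varepsilon$ for a positive proportion of primes. For general $q$, \cite[Theorem 1.9]{HPVZ} gives
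\begin{equation}\label{eq:old}
 \IM(d,q)\gg_d q^{\,d-O(1/\log\log d)-2\log t/\log p}.
\end{equation}
This is weaker than the trivial bound $q^{d-1}$ once $t\ge\sqrt p$. Our aim is to remove the dependence on $t$.

\subsection{Large characteristic}
In our first result the error depends on $p$ alone.

\begin{theorem}\label{thm:large}
There is an absolute constant $C$ such that, for all $d\ge2$ and all $q=p^t$,
\[
 \IM(d,q)\ge q^d-\Nik(d,q)\ge q^{\,d-2^{1-d}-\eta(p)},
 \qquad \eta(p)=C\,\frac{(\log\log p)^2}{\sqrt{\log p}}.
\]
\end{theorem}

The exponent is best possible, since every finite field satisfies
\begin{equation}\label{eq:upper}
 \IM(d,q)\ll_d q^{\,d-2^{1-d}};
\end{equation}
see the Appendix. The largest size $B(2,q)$ of a minimal blocking set in $\mathrm{PG}(2,q)$ lies between $q^2-\Nik(2,q)$ \cite[Proposition 1.12]{HPVZ} and $q^{3/2}+1$ \cite{BT}. Hence we have the following.

\begin{corollary}
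Fix $d$. Along any sequence of prime powers $q$ whose characteristics tend to infinity,
\[
 \IM(d,q)=q^{d-2^{1-d}+o(1)},\qquad \Nik(d,q)=q^d-q^{d-2^{1-d}+o(1)},
\]
and $B(2,q)=q^{3/2+o(1)}$.
\end{corollary}

\subsection{The story for small characteristic}
High powers of a small prime need a different construction.

\begin{theorem}\label{thm:fixed}
Fix a prime $p$ and $d\ge2$. As $q=p^t\to\infty$,
\[
 \IM(d,q)\ge q^{\,d-(p/(p+1))^{d-1}-o(1)}.
\]
\end{theorem}

For example, $\IM(2,q)\ge q^{4/3-o(1)}$ for all even $q$. Together with \eqref{eq:upper}, the theorem shows that $d-\log_q\IM(d,q)=e^{-\Theta_p(d)}$ for large $t$. Finally, we prove a bound of nearly this strength with no hypothesis on the field.

\begin{theorem}\label{thm:all}
There are an absolute $c>0$ and constants $\varepsilon_d\ll\exp(-cd/\log d)$ such that, for all $d\ge2$ and all prime powers $q$,
\[
 \IM(d,q)\gg_d q^{\,d-\varepsilon_d}.
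\]
\end{theorem}

By \eqref{eq:dict}, both theorems give Nikodym sets one dimension higher. Chao and Yu \cite{CY} conjectured that $\IM(d,q)\ll_d q^{d-1/d}$. Theorem~\ref{thm:fixed} refutes this in characteristic $2$ for every $d\ge5$. By Theorem~\ref{thm:all}, for large $d$ it fails along every sequence of fields with $q\to\infty$.

\subsection{Methods and earlier ideas}
Like Ruzsa \cite{Ru} and \cite{HPVZ}, we separate two points at the first digit where they differ. We detect that digit with Behrend's spheres \cite{Be}. The main new step for Theorem~\ref{thm:large} is a staggered arrangement of digits in which each test involves only about $\sqrt{\log p}$ of the $t$ coordinates of $\F_q$ over $\F_p$.

For Theorems~\ref{thm:fixed} and~\ref{thm:all}, the new step is to choose slopes adaptively, so that a point which fails a test can try again. Ranked blocks, and gluing them by adding ranks, are borrowed from Krachun \cite{Kr}. Treating $\F_q$ as a residue field of a curve with many rational points goes back to \cite{CC}.

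Section~\ref{sec:small} and the Appendix are included for completeness, and we claim no novelty for them. The former rests on Pohoata's use of totally real fields \cite{Po}. We recall the exponent $d-2^{1-d}$ for prime fields, the choice of multiquadratic fields, and the argument for \eqref{eq:upper} from an online note that we believe is due to S.~Zhang. We could not verify that reference, so we give full proofs.

\smallskip\noindent\textbf{Organization.}
Sections~\ref{sec:tests}--\ref{sec:small} prove Theorem~\ref{thm:large}. Section~\ref{sec:blocks}, which is independent of them, proves Theorem~\ref{thm:fixed}. Section~\ref{sec:circle} proves Theorem~\ref{thm:all}. Section~\ref{sec:end} discusses what remains open.

\section{Sequential tests and spheres}\label{sec:tests}

Let $\cN$ be a finite interval of integers, split into consecutive, possibly empty, intervals $\cN_1,\dots,\cN_{d-1}$. Let the elements $z$ of a set $Z\subset\F_q$ be labelled by distinct words $(D_\nu)_{\nu\in\cN}$. For each $\nu\in\cN$ suppose we have an element $c_\nu(z)\in\F_q$ depending only on the letter $D_\nu$, an additive map $L_\nu:\F_q\to\F_p$, and a set $E_\nu\subset\F_p$.

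\begin{lemma}\label{lem:tests}
Suppose that whenever the words of $z,z'\in Z$ first differ at $\nu\in\cN_s$, we have
\begin{equation}\label{eq:test}
 L_\nu\bigl((c_\nu(z)+\dots+c_\mu(z))(z'-z)\bigr)\notin E_\nu-E_\nu
 \quad\text{for all }\mu\in\cN_s,\ \mu\ge\nu.
\end{equation}
Then $q^d-\Nik(d,q)\ge q^{d-1}|Z|\prod_\nu(|E_\nu|/p)$.
\end{lemma}

\begin{proof}
For $w=(z,x_1,\dots,x_{d-1})\in Z\times\F_q^{d-1}$ and $\nu\in\cN_s$, put
\[
 F_\nu(w)=L_\nu\Bigl(x_s-z\sum_{\mu\in\cN_s,\ \mu<\nu}c_\mu(z)\Bigr).
\]
Let $P$ be the set of such $w$ with $F_\nu(w)\in E_\nu$ for all $\nu$. Translating the $E_\nu$ independently at random preserves \eqref{eq:test}, so we may assume that $P$ has at least the stated size. We show that its complement is a Nikodym set.

Let $w=(z,x)\in\F_q^d$. If $z\notin Z$, any line through $w$ with constant first coordinate misses $P$. Otherwise let $\nu_0$ be the first index with $F_{\nu_0}(w)\notin E_{\nu_0}$, or $\nu_0=\infty$ if $w\in P$. Take the direction $(1,u_1,\dots,u_{d-1})$, where $u_s=\sum_{\mu\in\cN_s,\,\mu<\nu_0}c_\mu(z)$.

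Suppose this line contains $w'=(z',x')\in P\setminus\{w\}$. Then $z'\ne z$; let their words first differ at $\nu$. For $\rho=\min(\nu,\nu_0)\in\cN_s$ we have
\[
 F_\rho(w')-F_\rho(w)=L_\rho\Bigl((z'-z)\sum_{\mu\in\cN_s,\ \rho\le\mu<\nu_0}c_\mu(z)\Bigr).
\]
If $\nu<\nu_0$, this contradicts \eqref{eq:test}. Otherwise the sum is empty, so $F_{\nu_0}(w')\notin E_{\nu_0}$, contradicting $w'\in P$.
\end{proof}

Our letters will come from the following codes. Here $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{lem:sphere}
For positive integers $B,k$ there is a set $\cC(B,k)\subset\{0,\dots,B-1\}^k$ of size at least $(B/128)^k$ with the following property. If $D\ne D'$ lie in $\cC(B,k)$, if $\xi-D$, $\zeta-D$, $\zeta'-D'$ lie in $[0,1)^k$, and if $\bigl||\zeta|^2-|\zeta'|^2\bigr|\le k$, then
\[
 3k\le\xi\cdot(\zeta-\zeta')\le kB^2 .
\]
\end{lemma}

\begin{proof}
An integer vector of length at most $5\sqrt k$ has $\ell^1$-norm at most $5k$, so there are at most $2^k\binom{6k}{k}\le128^k$ of them. Choose $\cC(B,k)$ greedily with distances at least $5\sqrt k$. Then $\Delta=\zeta-\zeta'$ has $|\Delta|\ge4\sqrt k$, and
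\[
 \xi\cdot\Delta=\tfrac12\bigl(|\Delta|^2+|\zeta|^2-|\zeta'|^2\bigr)+(\xi-\zeta)\cdot\Delta
 \ge\tfrac12|\Delta|^2-\tfrac k2-\sqrt k\,|\Delta|\ge3k.
\]
The upper bound holds because $\xi,\zeta,\zeta'\in[0,B)^k$.
\end{proof}

\section{Staggered digits for fields of large degree}\label{sec:stagger}

\begin{proposition}\label{prop:stagger}
If $p$ is sufficiently large and $t\ge\log p$, then
\[
 q^d-\Nik(d,q)\ge q^{\,d-2^{1-d}-O(1/\sqrt{\log p})},
\]
with an absolute implied constant.
\end{proposition}

\begin{proof}
Let $k=\lceil\sqrt{\log p}\,\rceil$ and $B=\lfloor(p/2k)^{1/(k+1)}\rfloor$. Write $\F_q=\F_p(\theta)$ with $\theta\ne0$, and let $\Tr$ be the trace to $\F_p$. The values $\Tr(\theta^iz)$, $0\le i<t$, are coordinates on $\F_q$. Put $n_1=\lfloor2^{1-d}t\rfloor$ and $n_{s+1}=2n_s+1$, so that $n_d\ge t$. Let
\[
 \cN=\{n_1,\dots,t-k\},\qquad \cN_s=\cN\cap[n_s,n_{s+1}).
\]

\emph{The set $Z$.} Consider words with letters $D_\nu=(D_{\nu,0},\dots,D_{\nu,k-1})\in\cC(B,k)$, and set $D_\nu=0$ for $\nu\notin\cN$. A word labels the element $z$ defined by
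\[
 \Tr(\theta^iz)=\sum_{a=0}^{k-1}B^aD_{i-a,a}\pmod p\qquad(0\le i<t).
\]
Thus $D_{\nu,a}$ is the base-$B$ digit in position $a$ of coordinate $\nu+a$. Since $B^k<p$, distinct words label distinct elements. Define $\zeta_\nu\in D_\nu+[0,1)^k$ by
\[
 \zeta_{\nu,a}=\sum_{j=0}^aB^{-j}D_{\nu+j,a-j}.
\]
The integer $\lfloor|\zeta_\nu|^2/k\rfloor$ takes at most $B^2$ values. By pigeonholing, these integers are all constant on some set $Z$ with
\[
 |Z|\ge\bigl((B/128)^kB^{-2}\bigr)^{|\cN|}.
\]

\emph{The tests.} Take
\[
 c_\nu(z)=\sum_{a=0}^{k-1}B^{k-1-a}D_{\nu,a}\theta^{a-\nu},\qquad
 L_\nu(x)=\Tr(\theta^{2\nu}x),\qquad E_\nu=\{0,\dots,kB^{k-1}-1\}.
\]
Suppose $z,z'\in Z$ first differ at $\nu\in\cN_s$, and let $\mu\in\cN_s$ with $\mu\ge\nu$. Put $h=z'-z$ and $h_i=\Tr(\theta^ih)$. Then, modulo $p$,
\[
 h_i=0\quad(0\le i<\nu),\qquad h_{\nu+a}=B^a(\zeta'_{\nu,a}-\zeta_{\nu,a})\quad(0\le a<k).
\]
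For $0\le j\le\mu-\nu$ we have
\[
 L_\nu(c_{\nu+j}(z)h)=\sum_{a=0}^{k-1}B^{k-1-a}D_{\nu+j,a}\,h_{\nu-j+a}.
\]
Since $j\le n_s\le\nu$, all indices $\nu-j+a$ lie in $[0,t)$, and the terms with $a<j$ vanish. Replace $a$ by $a+j$ and sum over $j$. The left side of \eqref{eq:test} is then the residue of the integer
\[
 B^{k-1}\,\xi\cdot(\zeta'_\nu-\zeta_\nu),\qquad\text{where}\quad
 \xi_a=\sum_{j=0}^{\min(\mu-\nu,\,k-1-a)}B^{-j}D_{\nu+j,a+j}.
\]
As $\xi\in D_\nu+[0,1)^k$, Lemma~\ref{lem:sphere} places this integer in $[-kB^{k+1},-3kB^{k-1}]$. Since $2kB^{k+1}\le p$, its residue is not in $E_\nu-E_\nu$. This proves \eqref{eq:test}.

\emph{The count.} Lemma~\ref{lem:tests} gives
\[
 q^d-\Nik(d,q)\ge q^{d-1}\left(\frac{kB^{2k-3}}{128^kp}\right)^{|\cN|}.
\]
We have $B=e^{O(\sqrt{\log p})}$ and $B^{k+1}\ge2^{-k-2}p/k$, so the fraction is at least $p^{1-O(1/\sqrt{\log p})}$. Also $|\cN|\ge(1-2^{1-d})t-k$, and $k/t=O(1/\sqrt{\log p})$.
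\end{proof}

\section{Fields of small degree}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
The complement of a hyperplane is a Nikodym set, so by enlarging $C$ we may assume that $p$ is large. By Proposition~\ref{prop:stagger} we may assume $t<\log p$. Put $\Lambda=\log\log p$, and let $r=2^j$ be the least power of $2$ with $r\ge\sqrt{\log p}/\Lambda$. The product of a Nikodym set with $\F_q$ is a Nikodym set. Hence, at a cost of $1/r$ in the exponent, we may assume $2^{d-1}\le r$.

\emph{The ring.} Split the first $2j$ primes into pairs. From the $i$th pair $\{\ell,\ell'\}$ choose $a_i\in\{\ell,\ell',\ell\ell'\}$ which is a square modulo $p$. Put $a_S=\prod_{i\in S}a_i$ and $A=a_1\cdots a_j$. Bertrand's postulate gives $\log A=O(\Lambda^2)$.

The ring $O=\Z[\sqrt{a_1},\dots,\sqrt{a_j}]$ has the $\Z$-basis $\omega_S=\sqrt{a_S}$, $S\subset\{1,\dots,j\}$, and admits a homomorphism $\pi:O\to\F_p$. Let $\|\alpha\|$ be the largest absolute value of a coefficient of $\alpha$. The field norm of $\alpha$ has absolute value at most $(rA\|\alpha\|)^r$, and is divisible by $p$ if $\pi(\alpha)=0$. So
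\begin{equation}\label{eq:norm}
 0<\|\alpha\|<p^{1/r}/(rA)\quad\Longrightarrow\quad\pi(\alpha)\ne0.
\end{equation}
Let $k=rt$, and let $(e_i)$, $(e_i^*)$ be trace-dual bases of $\F_q$ over $\F_p$. For $X=(X_{i,S})\in\Z^k$ put
\[
 z(X)=\sum_{i,S}X_{i,S}\,\pi(\omega_S)e_i,\qquad
 c(X)=\sum_{i,S}X_{i,S}\,\frac{A}{a_S}\,\pi(\omega_S)e_i^*.
\]
Then $\Tr(c(D)z(X))=\pi(\beta)$, where $\beta=\sum_{i,S,S'}D_{i,S}X_{i,S'}(A/a_S)\omega_S\omega_{S'}$. Since $\omega_S\omega_{S'}=a_{S\cap S'}\omega_{S\triangle S'}$, the constant coefficient of $\beta$ is $A\,D\cdot X$, and $\|\beta\|\le kA\|D\|_\infty\|X\|_\infty$.

\emph{The tests.} For $1\le s<d$ set
\[
 Y_0=\frac{p^{1/r}}{3rkA^2},\quad B=\lfloor Y_0^{2^{1-d}}\rfloor,\quad Y=B^{2^{d-1}},\quad
 B_s=B^{2^{s-1}},\quad M_s=Y/B_s^2.
\]
Thus $M_{d-1}=1$ and $M_{s-1}=B_sM_s$. Take $\cN_s=\{s\}$ and letters $D_s\in\cC(B_s,k)$. A word labels $z(\sum_sM_sD_s)$, and these elements are distinct by \eqref{eq:norm}. Let $\zeta_s=M_s^{-1}\sum_{\mu\ge s}M_\mu D_\mu\in D_s+[0,1)^k$. Fixing every $\lfloor|\zeta_s|^2/k\rfloor$ gives a set $Z$ of size at least $\prod_s(B_s/128)^kB_s^{-2}$.

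Put $c_s=c(D_s)$ and $L_s=\Tr$. Let $E_s$ be the image under $\pi$ of the elements with constant coefficient in $[0,M_s)$ and other coefficients in $[0,Y)$. By \eqref{eq:norm}, $|E_s|=Y^r/B_s^2$.

If two words first differ at $s$, then $z'-z=z(M_s(\zeta_s'-\zeta_s))$. So the left side of \eqref{eq:test} is $\pi(\beta)$ with $\|\beta\|\le kAY$. By Lemma~\ref{lem:sphere}, the constant coefficient of $\beta$ is at most $-3kAM_s$. For $\alpha,\alpha'$ in the box defining $E_s$ we therefore have $0<\|\beta-\alpha+\alpha'\|\le2kAY$. Now \eqref{eq:norm} gives \eqref{eq:test}.

\emph{The count.} Since $\prod_sB_s=Y/B$, Lemma~\ref{lem:tests} gives
\[
 q^d-\Nik(d,q)\ge q^{d-1}(Y/B)^{k-4}\,128^{-kd}\,(Y^r/p)^d.
\]
For large $p$ we have $Y_0^{1/r}\ge e^{\Lambda^2/5}\ge2r$, whence $Y\ge(1-\frac1{2r})^rY_0\ge Y_0/2$. So $pe^{-O(r\Lambda^2)}\le Y^r\le p$. Also $(Y/B)^k=(Y^r)^{t(1-2^{1-d})}$ and $d=O(\Lambda)$. The lower bound is thus at least
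\[
 q^{d-2^{1-d}}\exp\bigl(-O(tr\Lambda^3+r^{-1}\log p)\bigr)\ge q^{\,d-2^{1-d}-O(\Lambda^2/\sqrt{\log p})}.\qedhere
\]
\end{proof}

\section{Ranked blocks and function fields}\label{sec:blocks}

Now fix $p$ and put $\cO=\F_p[[T]]$. We write $f_i$ for the coefficient of $T^i$ in $f$.

\begin{definition}
A \emph{block} of length $b$, gain $a$ and height $V$ is a set $\Omega\subset(\cO/T^{2b})^2$ with a \emph{rank} $\varphi:\Omega\to\{1,\dots,V\}$ and a \emph{slope} $u:\Omega\to\cO/T^b$ having the following property. If $(z,x),(z',x')\in\cO^2$ reduce into $\Omega$ and
\begin{equation}\label{eq:line}
 x'-x=v(z'-z)\quad\text{for some $v\in\cO$ with }v\equiv u(z,x)\bmod T^b,
\end{equation}
then $\varphi(z',x')\ge\varphi(z,x)$, and equality implies $T^a\mid z'-z$. The \emph{density} of the block is $|\Omega|/p^{4b}$.

A pair $(c,\varepsilon)$ with $0<c\le1$ and $\varepsilon\ge0$ is \emph{admissible} for $p$ if, for some $C$ and all large $b$, there is a block of length $b$, gain $\lceil cb\rceil$, height at most $C^b$ and density at least $C^{-1}p^{-\varepsilon b}$.
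\end{definition}

A translate of a block is a block. The height may be exponentially large, because we will use many blocks side by side and fix only the sum of their ranks.

\begin{proposition}\label{prop:glue}
If $(c,\varepsilon)$ is admissible for $p$, then for fixed $d$ and $t\to\infty$,
\[
 \IM(d,q)\ge q^{\,d-(1+c)^{1-d}-\varepsilon d-o(1)}.
\]
\end{proposition}

\begin{proof}
We use standard facts about function fields \cite{St}. Fix $R$, and a function field over $\F_p$ with distinct rational places $P_1,\dots,P_R$. For example, adjoin to $\F_p(X)$ roots of $y^p-y=X^{jp+1}$ for $0\le j<R$; the place $X=0$ splits into $p^R$ rational places. Let $g$ be the genus, and let $\cL(m)$ be the Riemann--Roch space of $m(P_1+\dots+P_R)$. It is zero for $m<0$ and has dimension $mR+1-g$ for $m\ge2g$. Identify the completion at each $P_i$ with $\F_p((T))$.

For large $t$, the Hasse--Weil bound provides a place $Q$ of degree $t$. With $n=\lfloor(t-1)/R\rfloor$, evaluation at $Q$ embeds $\cL(n)$ in $\F_q$. Define
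\[
 b_1=\lceil(1+c)^{1-d}n\rceil,\qquad b_{s+1}=b_s+\lceil cb_s\rceil,\qquad a_s=n-b_s-2g-1.
\]
Then $a_d<0$, and $b_1+\dots+b_{d-1}\le dn$ for large $t$.

\emph{The points.} The set $W=\cL(a_1)\times\cL(n)^{d-1}$ has $q^{d-(1+c)^{1-d}-o(1)}$ elements. For $w=(z,x_1,\dots,x_{d-1})\in W$, expand at $P_i$ and put
\[
 w_{s,i}=\bigl((T^{a_s}z)_+,\ T^nx_s\bigr)\in\cO^2\qquad(1\le s<d),
\]
where $(\cdot)_+$ deletes the negative powers of $T$. Let $\Omega_{s,i}$ be independent random translates of the block of length $b_s$. For some choice of translates, at least a proportion $C^{-dR}q^{-\varepsilon d}$ of all $w$ have $w_{s,i}\in\Omega_{s,i}$ for every $s$ and $i$. Among these, keep a largest set $P$ on which each of the $d-1$ sums $\sum_i\varphi(w_{s,i})$ is constant. This loses a factor of at most $R^dC^{dn}$, so
\[
 |P|\ge q^{\,d-(1+c)^{1-d}-\varepsilon d-d(\log_pC)/R-o(1)}.
\]

\emph{The lines.} The map $\cL(n-a_s)\to(\cO/T^{b_s})^R$ sending $u$ to the expansions of $T^{n-a_s}u$ has kernel $\cL(2g+1)$. Comparing dimensions shows that it is onto. So for $w\in P$ we can choose $u_s\in\cL(n-a_s)$ whose image consists of the slopes of $w_{s,1},\dots,w_{s,R}$. Through $w(Q)\in\F_q^d$ draw the line with direction $(1,u_1(Q),\dots,u_{d-1}(Q))$.

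Suppose it contains $w'(Q)$ with $w'\in P$, and put $h=z'-z$. We show by induction that $h\in\cL(a_s)$ for all $s\le d$; this is clear for $s=1$. If it holds for some $s<d$, then $x'_s-x_s-u_sh$ lies in $\cL(n)$ and vanishes at $Q$, so it is zero. At each $P_i$ we get
\[
 T^n(x_s'-x_s)=(T^{n-a_s}u_s)(T^{a_s}h),
\]
which is \eqref{eq:line} for $w_{s,i}$ and $w'_{s,i}$. Thus $\varphi(w'_{s,i})\ge\varphi(w_{s,i})$ for each $i$. The sums agree, so equality holds throughout. Hence $T^{\lceil cb_s\rceil}$ divides $T^{a_s}h$ at every $P_i$, that is, $h\in\cL(a_{s+1})$.

As $a_d<0$, we obtain $h=0$ and $w'=w$. So $\IM(d,q)\ge|P|$. Since $R$ is arbitrary and $C$ does not depend on it, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
It suffices to show that $(c,0)$ is admissible whenever $0<c<1/p$. Given $(z,x)$, start with $I=0$. For $j=0,\dots,b-1$, let $y_j$ be the coefficient of $T^{I+j}$ in
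\[
 x-(u_0+u_1T+\dots+u_{j-1}T^{j-1})z.
\]
If $y_j=0$, set $u_j=1$ and increase $I$ by one. Otherwise set $u_j=0$. The slope is $\sum_ju_jT^j$, and the rank is the lexicographic position of the binary word $(1-u_j)_j$. The height is $2^b$.

Let $\Omega$ consist of the inputs that end with $I\ge cb$. Each step reads a new coefficient of $x$, so for a random input the $y_j$ are independent and uniform. Hence the density of $\Omega$ tends to $1$.

Assume \eqref{eq:line} and put $h=z'-z$. Suppose that before step $j$ the two words agree and $T^I\mid h$. Then $y_j'-y_j=u_jh_I$. If $u_j=0$, the letters agree and $I$ is unchanged. If $u_j=1$ and $h_I=0$, the letters agree and $T^{I+1}\mid h$. If $u_j=1$ and $h_I\ne0$, then $(z',x')$ has the larger letter. By induction, either its rank is larger, or the ranks agree and $T^{\lceil cb\rceil}\mid h$.
\end{proof}

\section{Blocks from the circle}\label{sec:circle}

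The last block needs about $p$ steps for each coefficient of $z$. We now speed this up by placing $\F_p$ in $\R/\Z$ and locating each coefficient approximately at first. Many coefficients can then be refined in one step, as in Section~\ref{sec:stagger}.

\begin{proposition}\label{prop:circle}
Let $e\ge8$ be an integer and suppose $\ell:=\lceil\log_2p\rceil\le2^e$. Then $(c,3\cdot2^{-e})$ is admissible for $p$, for some $c\gg1/\log e$ with an absolute implied constant.
\end{proposition}

\begin{proof}
Put $\delta=2^{-e}$, $N=\lfloor(b-\ell)/10\rfloor$ and $G(\zeta)=\int_0^\zeta\lfloor s\rfloor\,ds$.

\emph{The procedure.} The input consists of $z_i,x_i\in\R/\Z$ for $0\le i<2b$. We maintain an index $I$ and integers $u_j$, all initially zero. For each $i<I$, and possibly for $i=I$, we also maintain a half-open arc $A_i\ni z_i$ of length $2^{-k_i}$. The rules will ensure that
\begin{equation}\label{eq:prec}
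 k_i=3e+e\min(I-i,\ell)\qquad(i<I).
\end{equation}
At step $\nu=0,\dots,N-1$, put $m=I+10\nu$ and let $y\in[0,1)$ represent $x_m-\sum_{j\le m}u_jz_{m-j}$. The step outputs a letter, as follows.

\begin{enumerate}
\item \emph{Opening step}, used if $A_I$ is undefined. Let $\Phi\in[0,1)$ represent $z_I-y$. The step succeeds if $y<1/32$. It then outputs $\sigma=\lfloor32\Phi\rfloor$, adds $1$ to $u_{m-I}$, and sets $A_I=[\frac\sigma{32},\frac{\sigma+2}{32})$, so that $k_I=4$.
\item \emph{Refining step}, used otherwise. Define
\[
\begin{array}{llll}
 S=\{I\},&\gamma=\min(\lfloor k_I/2\rfloor,3e-k_I),&\lambda=k_I+\gamma&\text{if }k_I<3e,\\
 S=\{i\ge0:I-\ell<i\le I\},&\gamma=e,&\lambda=4e&\text{if }k_I=3e.
\end{array}
\]
For $i\in S$ let $\zeta_i\in[0,2^\gamma)$ be the position of $z_i$ in $A_i$, in units of $2^{-k_i-\gamma}$. Put $D_i=\lfloor\zeta_i\rfloor$ and
\[
 \Phi=2^{-\lambda}\sum_{i\in S}G(\zeta_i)-y.
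\]
The step succeeds if $y<1/2$. It then outputs $(\lfloor\Phi/\delta^8\rfloor,(D_i)_{i\in S})$. For each $i\in S$ it adds the integer $2^{k_i+\gamma-\lambda}D_i$ to $u_{m-i}$, and replaces $A_i$ by the one of its $2^\gamma$ equal subarcs containing $z_i$. In the second case it also increases $I$ by one.
\end{enumerate}
A step that fails outputs $\infty$ and changes nothing. Order the letters of each kind lexicographically, with $\infty$ last. The alphabet is finite and independent of $b$, and the word so far determines the state. The rules show that
\begin{equation}\label{eq:incr}
 \text{step $\nu$ changes only $u_{10\nu+a}$ for $0\le a<\ell$, and by at most $\delta^{-a-1}$.}
\end{equation}
In particular $u_j=0$ for $j\ge b$. The index $I$ increases after every $K$ successes, where $K=O(\log e)$.

\emph{Good inputs.} Call an input \emph{good} if
\begin{itemize}
\item[(a)] $2^kz_i$ is at distance at least $\delta^3$ from $\Z$, for $i<b$ and $1\le k\le4e\ell$;
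\item[(b)] at each step, $y$ is at distance more than $\delta^9$ from $\frac1{32}\Z$, and $\Phi$ is at distance more than $\delta^9$ from $\delta^8\Z$;
\item[(c)] at least $N/128$ steps succeed.
\end{itemize}
A uniformly random input satisfies (a) with probability at least $(1-\delta)^b$, because $8e\ell\delta^3\le\delta$. Fix such a $z$. Since $m$ strictly increases, each $y$ is uniform given the past. Condition (b) excludes a set of values of $y$ of measure at most $64\delta^9+2\delta\le3\delta$.

Consider the process that draws each $y$ uniformly from its allowed values. Its law has density at most $(1-3\delta)^{-N}$ with respect to the original law. In this process each step succeeds with probability at least $1/32-3\delta\ge1/64$, so (c) holds with probability at least $1/128$. The good inputs therefore have measure at least
\[
 (1-\delta)^b(1-3\delta)^N/128\ge2^{-3\delta b}/128.
\]

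Map $(\cO/T^{2b})^2$ into the space of inputs by dividing all coefficients by $p$ and adding a fixed vector. For a suitable vector, the preimage $\Omega$ of the good inputs has density at least $2^{-3\delta b}/128$. Let the rank be the lexicographic position of the output word, and let the slope be the final $\sum_ju_jT^j$ modulo $p$. The height is exponential in $b$.

\emph{The block property.} Take two points of $\Omega$ satisfying \eqref{eq:line}, and let $h_i\in\frac1p\Z/\Z$ be the difference $z_i'-z_i$ of their inputs. Put $h_i=0$ for $i<0$. Suppose their words agree before step $\nu$. By \eqref{eq:prec}, $h_{I-a}$ is within $\delta^{3+a}$ of zero for $a\ge1$, and equals zero for $a\ge\ell$. With $u_j$ denoting the current values,
\[
 y'-y\equiv\sum_j(v_j-u_j)h_{m-j}\pmod1.
\]
The terms with $j\ge b$ vanish, as then $m-j\le I-\ell$. For $j<b$, $v_j-u_j$ is congruent modulo $p$ to the sum of the increments made by the unprimed point at steps $\nu,\nu+1,\dots$. By \eqref{eq:incr}, the steps after $\nu$ contribute a real number $\rho$ with
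\[
 |\rho|\le\sum_{r\ge1}\sum_{a=0}^{\ell-1}\delta^{-a-1}\delta^{3+10r+a}<\delta^9.
\]

We claim that the primed letter at step $\nu$ is at least the unprimed one. If the unprimed step fails, then $y'-y\equiv\rho$, so by (b) both steps fail. If only the primed step fails, the claim is clear. If both succeed in an opening step, then $y'-y\equiv h_I+\rho$. Thus $\Phi'-\Phi\equiv-\rho$, and the letters agree by (b).

It remains to treat two successful refining steps. Here
\[
 y'-y\equiv2^{-\lambda}\sum_{i\in S}D_i(\zeta_i'-\zeta_i)+\rho\pmod 1.
\]
Both sides lie in $(-\frac12,\frac12)$, because $|S|2^{2\gamma-\lambda}\le\frac14$. So they are equal, and
\[
 \Phi'-\Phi=2^{-\lambda}\sum_{i\in S}\int_{\zeta_i}^{\zeta_i'}(\lfloor s\rfloor-D_i)\,ds-\rho.
\]
An integral is zero if $D_i'=D_i$. Otherwise it is at least the distance from $\zeta_i'$ to $\Z$. That distance is at least $\delta^3$ by (a), since $\zeta_i'\equiv2^{k_i+\gamma}z_i'\pmod1$. So if $D'=D$, the letters agree by (b). If $D'\ne D$, then $\Phi'-\Phi\ge\delta^7-\delta^9>\delta^8$, and the primed letter is larger. This proves the claim.

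Hence the rank cannot decrease. If the words agree, then $h_i=0$ for $i\le I-\ell$, where the final index satisfies $I\ge\lfloor N/(128K)\rfloor$ by (c). For large $b$ this gives gain $\lceil cb\rceil$ with $c=1/(2000K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $e=d+8$. If $\log_2p>2^e$, then $\eta(p)\ll(\log p)^{-1/3}\ll2^{-d/3}$, and Theorem~\ref{thm:large} suffices. For each of the finitely many other primes, Propositions~\ref{prop:glue} and~\ref{prop:circle} give, for large $t$,
\[
 d-\log_q\IM(d,q)\le(1+c)^{1-d}+3d\,2^{-e}+2^{-d},\qquad c\gg1/\log d.
\]
The finitely many remaining $q$ are absorbed into the implied constant.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have not determined the exponent in fixed characteristic. In particular, we do not know whether $\IM(2,q)=q^{3/2-o(1)}$ for $q=2^t$ with $t$ prime. Nor do we know whether the factor $\log d$ in Theorem~\ref{thm:all} can be removed.

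The first question cannot be settled by constructions like ours. A planar matching with $m_1$ first coordinates and $m_2$ slopes has size at most $q\min(m_1,m_2)$, and ours have $m_1m_2\le q^{1+o(1)}$. Reaching the exponent $3/2$ would force $m_1,m_2\le q^{1/2+o(1)}$. For fixed $p$ this is excluded by the rank method of Croot, Lev and Pach \cite{CLP}.

\begin{proposition}
For each prime $p$ there is $c_p>0$ with the following property. If an induced matching in $\F_q^2$ consists of points $(z,x)$ with at most $m$ values of $z$ and lines $x=uz+b$ with at most $m$ values of $u$, then its size is at most $2mq^{1-c_p}+q^{5/4}+1$.
\end{proposition}

\begin{proof}
The point-line matrix with entries $1-(x-b-uz)^{q-1}$ is the identity. Let $\sigma$ denote the base-$p$ digit sum and put $H=(p-1)t$. By Lucas's theorem, each monomial $x^ib^j(uz)^k$ of $(x-b-uz)^{q-1}$ has $\sigma(i)+\sigma(j)+\sigma(k)=H$. Choose $\gamma=\gamma(p)>0$ so small that at most $q^{1/4}$ integers $0\le k<q$ have $\sigma(k)\le2\gamma H$. By Hoeffding's inequality, at most $q^{1-c_p}$ integers $0\le i<q$ have $\sigma(i)\le(\frac12-\gamma)H$. For each such $i$, the terms with this power of $x$ form a matrix of rank at most $m$. The same holds for $j$. At most $q^{5/4}$ monomials remain, each of rank at most one.
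\end{proof}

\appendix
\section{The upper bound}

We prove \eqref{eq:upper}. Fix an induced matching in $\F_q^d$. Let $X\subset\overline{\F}_q^{\,d}$ be an irreducible variety of dimension $k\ge1$ and degree $\Delta$, containing $L\ge1$ of its lines. We show by induction on $k$ that $L\ll_d\Delta q^{k-2^{1-k}}$. The case $k=1$ is clear, and the case $k=d$ is \eqref{eq:upper}.

Let $H(n)$ be the dimension of the space of polynomials of degree at most $n$ restricted to $X$. Then $H(n)\le\Delta\binom{n+k}{k}$ \cite{Ch}. The standard monomials of the homogenized ideal are closed under division. Counting pairs of a monomial and a variable, weighted by the exponent, gives $(n+1)H(n+1)\le(n+d+1)H(n)$. Hence
\begin{equation}\label{eq:hilb}
 H(n+1)-H(n)\ll_d\Delta(n+1)^{k-1}.
\end{equation}

Let $r=\lceil C_d\Delta q^k/L\rceil$ with $C_d$ large. If $r>q$ we are done, so assume $r\le q$. Put $n=r(q-1)-1$ and $n'=(r+d)q$. By \eqref{eq:hilb}, $H(n')-H(n)\ll_d\Delta q^kr^{k-1}$, so our choice of $r$ gives $H(n')-H(n)<Lr^k/k!$.

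For $w\in X\cap\F_q^d$ let $J_w$ be the local ring of $X$ at $w$ modulo the $r$th power of its maximal ideal. Noether normalization of the tangent cone gives $\dim J_w\ge\binom{r+k-1}{k}\ge r^k/k!$. Modulo $(x_1^q-x_1,\dots,x_d^q-x_d)^r$, every polynomial is congruent to one of degree at most $n'$. The Chinese remainder theorem therefore gives $\sum_w\dim J_w\le H(n')$.

Deleting the $L$ points matched to our lines makes this sum smaller than $H(n)$. So some polynomial $f$ of degree at most $n$, nonzero on $X$, vanishes in every remaining $J_w$. On each of the $L$ lines it has $r(q-1)>n$ zeros counted with multiplicity, so it vanishes on all of them. By B\'ezout's theorem, the components of $X\cap\{f=0\}$ have dimension $k-1$ and total degree at most $\Delta rq$. By induction,
\[
 L\ll_d r\Delta q^{k-2^{2-k}}\ll_d(1+\Delta q^k/L)\,\Delta q^{k-2^{2-k}},
\]
and hence $L\ll_d\Delta q^{k-2^{1-k}}$. \qed

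\end{document}
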